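\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Qb}{\overline{\mathbf Q}_p}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\bV}{\mathbf V}
\newcommand{\VV}{\mathbb V}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fa}{\mathfrak a}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\GL}{GL}
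\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\title[Ordinary representations for split groups]{Ordinary representations and companion forms for split reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Breuil and Herzig attach a representation $\Pi(\rho)^{\ord}$ of $G(\Qp)$ to a generic ordinary parameter $\rho$ of a split group $G$. Suppose that completed cohomology is concentrated in one degree and has associated Galois representations. We prove that the part of a generic Hecke eigenspace built from principal series is a direct sum of copies of $\Pi(\rho)^{\ord}$, both $p$-adically and modulo $p$. We also construct all ordinary companion forms modulo every power of $p$, at the same tame level and with the same multiplicity. The group may have any Dynkin type, and no patching is used.
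\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The completed cohomology of modular curves realizes the $p$-adic Langlands correspondence for $\GL_2(\Qp)$ \cite{Em3}. In particular, it detects whether an ordinary Galois representation splits at $p$. This was first proved in \cite{BE}, and it is the $p$-adic counterpart of Gross's theorem on companion forms \cite{Gr}.

Let $G$ be a split group over $\Qp$ with connected centre and simply connected derived group. To a generic Galois representation $\rho$ with values in a Borel subgroup of $\wh G$, Breuil and Herzig \cite{BH} attach a finite length representation $\Pi(\rho)^{\ord}$ of $G(\Qp)$. They expect it to be the part of the Langlands correspondent of $\rho$ that is made of principal series. For definite unitary groups they state this as a conjecture on completed cohomology, in characteristic $0$ and in characteristic $p$ \cite[Conjectures 4.2.2 and 4.2.5]{BH}.

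Bergdall and Chojecki \cite{BC} embedded $\Pi(\rho)^{\ord}$ in the completed cohomology of $\mathrm U(3)$ in indecomposable cases, using eigenvarieties. For $\mathrm U(n)$, under Taylor--Wiles hypotheses, there is an embedding modulo $p$ \cite{BH}, whose multiplicities are studied in \cite{En}. Under such hypotheses there is also an embedding at crystalline points \cite{BH2}, based on \cite{BHS}. Companion forms have been constructed by automorphy lifting, modulo $p$ for unitary groups and $\GSp_4$ in \cite{GG}, and modulo $p^m$ for $\GL_2$ in \cite{AM}. Here we treat all the groups for which $\Pi(\rho)^{\ord}$ is defined, by one argument that works in both characteristics.

\subsection*{Results}
Let $p$ be odd. We work with an \emph{arithmetic family} $(V,A)$ (Definition \ref{def:family}). This is an admissible Banach representation $V$ of $G(\Qp)$, injective over $G(\Zp)$, with an action of a Hecke algebra $A$. Let $x$ be a point of $A$ of characteristic $0$ or $p$, with ideal $\fp$. Let $\bV$ be $V$ in the first case and its reduction in the second. We assume that near $x$ there is a $\wh G$-valued representation $\rho$ of $\mathrm{Gal}(\Qb/\Qp)$ with the expected weights and Frobenius eigenvalues at classical points (Definition \ref{def:gal}). Examples come from definite unitary groups, unitary Shimura varieties and Siegel threefolds (Section \ref{sec:ex}).

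Write $\bV[\fp]^{\ord}$ for the sum of the finite length subrepresentations of the eigenspace $\bV[\fp]$ whose constituents are principal series.

\begin{theoA}
Suppose that $\rho_x$ is generic ordinary. There is an integer $d\geq 0$ such that
\[
\bV[\fp]^{\ord}\simeq\bigl(\Pi(\rho_x)^{\ord}\bigr)^{\oplus d}.
\]
We have $d\geq1$ if and only if $\bV[\fp]$ contains a non-zero ordinary vector. If $x$ is classical of Iwahori level at $p$, then $d$ is its classical multiplicity.
\end{theoA}

The point $x$ need not be classical. In characteristic $0$ there is no condition on the reduction of $\rho_x$.

Call a Borel subgroup stable under $\rho_x$ a \emph{refinement}. Each refinement $\fb$ gives a completed Hida family $N_\fb$, possibly zero. It is a module over the completed local ring $\wh A$ of $A$ at $x$.

\begin{theoB}
Suppose that $\rho_x$ is generic ordinary. Each refinement $\fb$ lifts to $\rho$ modulo the annihilator of $N_\fb$. If $\fa\subset\wh A$ has finite colength and two refinements $\fb,\fb'$ lift to $\rho\bmod\fa$, then
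\[
N_\fb/\fa N_\fb\simeq N_{\fb'}/\fa N_{\fb'}
\]
as $\wh A$-modules.
\end{theoB}

For example, take $x$ of characteristic $p$ and a system of eigenvalues $A\to\OO/\varpi^m$. Then $\Hom_A(N_\fb,\OO/\varpi^m)$ is the space of ordinary eigenforms modulo $\varpi^m$ of type $\fb$. So one ordinary eigenform of exact order $\varpi^m$ has a companion of exact order $\varpi^m$ for each triangulation of its local Galois representation, and it has companions of no other type. The tame level does not change.

Both theorems rest on a statement in families. For a simple root $\alpha$, the Levi subgroup of the corresponding parabolic $P_\alpha$ is the product of $\GL_2$ and a torus. We may therefore apply Colmez's functor to the $P_\alpha$-ordinary part of $V$. Completing at $(x,\fb)$ gives a Galois module $\VV_{\fb,\alpha}$ over a local Hecke algebra $S$.

\begin{theoC}
Suppose that $\rho_x$ is generic ordinary. Over $S$, the representation $\rho$ preserves a unique parabolic of type $\alpha$ lifting the one that contains $\fb$. Let $\tau$ be the $\GL_2$-component of its Levi quotient. Then $\VV_{\fb,\alpha}\simeq\tau\otimes_S\NN$ for a finitely generated $S$-module $\NN$.
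\end{theoC}

Let us explain the proof. Density of classical points shows that $\VV_{\fb,\alpha}$ satisfies the Cayley--Hamilton identity of $\tau$. This step follows \cite{CEGGPS,Pan,BD}, and a related argument appears in \cite{Iv}. It does not determine the extension classes, because $\tau$ is reducible at $x$. The reducibility function $f$ has two factorizations: $f=\beta\gamma$ on the Galois side and $f=bc$ on the automorphic side. Hida theory in two adjacent Weyl chambers shows that $b$ divides $\beta$ and that $c$ divides $\gamma$. Since $f$ is not a zero divisor, the factorizations agree. This proves Theorem C, and Theorem B follows by moving along galleries.

For Theorem A one must also exclude extensions that involve several simple roots at once. No single $P_\alpha$-ordinary part detects these. We attach to each such extension a normal vector to the ordinary deformation space, and show that different simple roots give independent directions.

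The results have three limitations. We do not determine the whole eigenspace, or prove that it depends only on $\rho_x$. We do not prove $d\geq1$ from a hypothesis on $\rho_x$ alone. Finally, the conjectures of \cite{BH} also allow proper subquotients of reducible principal series in the definition of the ordinary part, and we do not consider those constituents.

\subsection*{Organization}
Section \ref{sec:fam} contains the definitions and examples. Theorems C and B are proved in Section \ref{sec:comp}. Section \ref{sec:ext} studies extensions of principal series by an eigenspace, and Section \ref{sec:bh} deduces Theorem A.

\subsection*{Notations}
The field $E/\Qp$ is finite, contains $\mu_p$, and is enlarged when needed. It has integers $\OO$, uniformizer $\varpi$ and residue field $k$. The group $G$ is as above, is not a torus, and is split over $\Zp$. We use the same letter for an algebraic group and its $\Qp$-points, and a subscript $0$ for its $\Zp$-points. Fix $B=TN$, with opposite $B^-$, simple roots $\Delta$ and Weyl group $W$. Fix $\theta\in X^*(T)$ with $\langle\theta,\alpha^\vee\rangle=1$ for all $\alpha\in\Delta$. For $\lambda$ dominant, $F_\lambda$ is the algebraic representation of highest weight $\lambda$, and $F^L_\lambda$ is its analogue for a Levi subgroup $L$.

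Put $\GG=\mathrm{Gal}(\Qb/\Qp)$. Class field theory identifies the cyclotomic character $\varepsilon$ with $z\mapsto z|z|$, and we give it Hodge--Tate weight $1$. Unitary characters of $T$ are identified with homomorphisms $\GG\to\wh T$. We put
\[
I(\chi)=\Ind_{B^-}^G\bigl(\chi\cdot(\varepsilon^{-1}\circ\theta)\bigr),
\]
with continuous induction in characteristic $0$ and smooth induction in characteristic $p$. The same induction to the Levi subgroup $L_\alpha$ of $P_\alpha$ is $I_\alpha(\chi)$. Extensions are computed among admissible unitary Banach representations, respectively admissible smooth $k$-representations.

\section{Families and refinements}\label{sec:fam}

\subsection{Ordinary parts}\label{sec:ord}
Let $P=LU$ be a standard parabolic. We recall some facts from \cite{Em1,Em2}. On admissible representations, smooth or unitary Banach, $\Ord_P$ is right adjoint and left inverse to $\Ind_{P^-}^G$. It preserves admissibility and is transitive. It is given by $\Ord_P\Pi=e\Pi^{U_0}$, where $e=\lim U_z^{n!}$ and $U_z$ is the Hecke operator of a central element $z$ of $L$ that strictly contracts $U_0$.

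This formula has two consequences. First, $\Ord_P$ is exact on sequences that split over $G_0$. Second, suppose the dual of the unit ball of $\Pi$ is projective over $\OO[[G_0]]$. Then the dual of the unit ball of $\Ord_P\Pi$ is projective over $\OO[[L_0]]$, and $\Ord_P$ commutes with reduction modulo $\varpi^n$.

We write $\Ord$ for $\Ord_B$ twisted by $\varepsilon\circ\theta$, so that $\Ord I(\chi)=\chi$. We use the same symbol for representations of $L_\alpha$. A subscript $\chi$ denotes a generalized eigenspace.

\subsection{Arithmetic families}

\begin{defi}\label{def:family}
An arithmetic family consists of an admissible unitary $E$-Banach representation $V$ of $G$, with unit ball $V^\circ$, and a complete noetherian local $\OO$-algebra $A$ with residue field $k$, such that:
\begin{enumerate}
\item $M=\Hom_\OO(V^\circ,\OO)$ is projective over $\OO[[G_0]]$;
\item $A$ acts continuously on $M$, commuting with $G$;
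\item over $\Qb$, the space of locally algebraic vectors of $V$ is a direct sum of irreducible representations $F_\lambda\otimes\pi$, with $\pi$ smooth, on each of which $A$ acts by a character.
\end{enumerate}
\end{defi}

A \emph{point} is an $\OO$-algebra map $x:A\to\kappa$ with $\kappa=E$ or $k$. Its kernel is $\fp$. If $\kappa=E$, put $\bV=V$ and let $\wh A$ be the completion of $A[1/p]$ at $x$. If $\kappa=k$, put $\bV=V^\circ/\varpi$ and $\wh A=A$.

For an unramified character $\eta$ of $T$, define $\varphi_\eta\in\wh T(\Qb)$ by
\[
\mu(\varphi_\eta)=\eta(\mu(p))\,p^{-\langle\theta,\mu\rangle}\qquad(\mu\in X_*(T)=X^*(\wh T)).
\]
An irreducible subquotient of the smooth unnormalized induction $\Ind_{B^-}^G\eta$ is said to have \emph{parameter} $\varphi_\eta$. The parameter is well defined up to $W$. We use the same terminology for Levi subgroups.

\begin{defi}\label{def:gal}
A Galois representation near $x$ consists of an \'etale $A$-algebra $A'$, equal to $A$ if $\kappa=k$, an extension of $x$ to $A'$, and a homomorphism $\rho:\GG\to\wh G(A')$, such that:
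\begin{enumerate}
\item $\rho$ is continuous over every Artinian quotient of $\wh A$;
\item if $y:A'\to\Qb$ and the $y$-eigenspace of $V\otimes\Qb$ contains $F_\lambda\otimes\pi$, with $\pi$ of parameter $\varphi_\eta$, then $\rho_y$ is semistable, its Hodge--Tate cocharacter is conjugate to $\lambda+\theta$, and its semisimplified Frobenius is conjugate to $\varphi_\eta$.
\end{enumerate}
\end{defi}

\subsection{Examples}\label{sec:ex}
(1) Take a definite unitary group in $n$ variables for a CM field $F$ in which $p$ splits completely, and a sufficiently small tame level. Let $V$ and $A$ be the completed cohomology and the big Hecke algebra, localized at a maximal ideal. Here $G$ is a product of copies of $\GL_n$. Definition \ref{def:family} holds because $G_0$ acts freely on the adelic double quotient and classical automorphic forms decompose discretely.

The algebra $A$ carries an $n$-dimensional determinant of the Galois group of $F$. If it is absolutely irreducible at $x$, it comes from a representation over an \'etale neighbourhood of $x$ \cite{Ch}. Restriction to the decomposition groups above $p$ gives $\rho$. Condition (2) of Definition \ref{def:gal} is classical local-global compatibility \cite{CH,BLGGT}. The choice $\theta=(0,-1,\dots,1-n)$ accounts for the twist by $\varepsilon^{n-1}\circ\det$ in \cite[Conjecture 4.2.2]{BH}.

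(2) Take a unitary Shimura variety for such a field $F$, or a Siegel threefold, at a neat tame level. Localize at a maximal ideal with absolutely irreducible Galois representation. Assume that, at every level at $p$, the localized mod $p$ cohomology equals the compactly supported one and lies in the middle degree. Vanishing theorems of this kind for generic ideals are in \cite{CS,HL,YZ}.

Completed homology is then computed by a perfect complex of $\OO[[G_0]]$-modules with Tor-amplitude in a single degree, so it is projective. The locally algebraic vectors are classical interior cohomology, which is semisimple. Thus we obtain an arithmetic family. The Galois representations, suitably normalized, are supplied by the references in (1), and by \cite[\S2]{BCGP} for $\GSp_4$.

\subsection{Refinements}
From now on we fix $(V,A)$, $x$ and $\rho$. We assume that $\rho_x$ is \emph{generic ordinary}. This means that a conjugate of $\rho_x$ has values in $\wh B(\kappa)$ and that its diagonal character $\chi$ satisfies
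\[
\chi\circ\alpha^\vee\notin\{1,\varepsilon^{\pm1}\}\ \text{ for every root }\alpha,\qquad w\chi\neq\chi\ \text{ for }1\neq w\in W.
\]
For $\GL_n$ and $\GSp_4$ the first condition implies the second.

A \emph{refinement} is a fixed point $\fb$ of $\rho_x$ on $\wh G/\wh B$. It has a diagonal character $\chi_\fb$. If $\fb'$ is in relative position $w$ to $\fb$, then $\chi_{\fb'}=w^{-1}\chi_\fb$.

\begin{lemm}\label{lem:ref}
Let $P=LU$ be standard.
\begin{enumerate}
\item The fixed scheme of $\rho_x$ on $\wh G/\wh P$ consists of finitely many reduced $\kappa$-points, each the image of a refinement. Two refinements have the same image if and only if their characters are $W_L$-conjugate.
\item Given a deformation of $\rho_x$ to a complete local ring, a fixed point lifts in at most one way. It lifts exactly over the quotients in which a certain ideal $\fj_P$ vanishes.
\item If $\fb$ and $\fb'$ lift to a deformation over an Artinian ring, then each member of a minimal gallery from $\fb$ to $\fb'$ is a refinement, and it lifts too.
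\end{enumerate}
\end{lemm}

\begin{proof}
Suppose $\rho_x$ has values in $\wh B$. Each $\wh B$-orbit in $\wh G/\wh P$ is the isomorphic image of a Bruhat cell of $\wh G/\wh B$. A reduced word identifies this cell with a space of galleries, which is an iterated bundle of affine lines. On a stable line in this tower, $\GG$ acts with linear part $\chi\circ\alpha^\vee\neq1$ for some root $\alpha$. So each orbit has at most one fixed point, and that point is rational. The tangent space at a fixed point is filtered by such characters, so it has no invariants. The last assertion of (1) holds because $\chi$ has trivial stabilizer in $W$.

The fixed scheme of a deformation is proper with finite special fibre, hence finite. By (1) and Nakayama's lemma, each of its connected components is a closed subscheme of the base. This is (2).

For (3), use the lift of $\fb$ to make the deformation $\wh B$-valued. The normal space to the Bruhat cell at $\fb'$ has no invariants. By induction on the length of the ring, the lift of $\fb'$ therefore lies in that cell. The gallery of a given reduced type between the two lifts is unique, so it is fixed by $\GG$.
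\end{proof}

By \cite[Lemma 3.1.4]{BH} we may write $L_\alpha=\GL_2\times T'$ with $T'$ a torus. Accordingly we write $\chi=(\chi_1,\chi_2,\chi')$, where $\chi\circ\alpha^\vee=\chi_1/\chi_2$. A refinement $\fb$ gives an $\wh L_\alpha$-valued representation, whose $\GL_2$-component has the form $\left(\begin{smallmatrix}\chi_{\fb,1}&*\\0&\chi_{\fb,2}\end{smallmatrix}\right)$. Let $\Delta_\fb$ be the set of $\alpha\in\Delta$ for which this extension is non-split. Then $\alpha\notin\Delta_\fb$ exactly when some refinement is in relative position $s_\alpha$ to $\fb$. Lemma \ref{lem:ref}(3) gives the following.
\begin{equation}\label{eq:gallery}
\parbox{0.85\textwidth}{If a refinement is in relative position $w$ to $\fb$, then no reduced word for $w$ begins with $s_\alpha$ for $\alpha\in\Delta_\fb$.}
\end{equation}

\section{On companion forms}\label{sec:comp}

\subsection{The correspondence in semisimple rank one}
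Let $L=L_\alpha$. A \emph{pseudocharacter of $\wh L$} is a two-dimensional pseudocharacter of $\GG$ together with a homomorphism $\GG\to\wh T'$. We view it as a map from $\GG$ to the adjoint quotient of $\wh L$. We need the following results of Berger, Breuil, Colmez, Emerton, Pa\v sk\=unas and Tung.

\begin{theo}\label{thm:gl2}
Let $\Pi$ be an admissible unitary Banach representation of $L$, and $M_\Pi$ the dual of its unit ball.
\begin{enumerate}
\item A finite product $R_L$ of deformation rings of residual pseudocharacters of $\wh L$ acts on $M_\Pi$ through the centre of the category. Colmez's functor $\VV$ is exact, and $\VV(M_\Pi)$ is a finitely generated $R_L$-module with an action of the Cayley--Hamilton algebra of $\GG$. For a maximal ideal $\mathfrak n$ of $R_L[1/p]$, the space $\Pi[\mathfrak n]$ has finite length. If $\mathfrak n$ is reducible, its constituents are subquotients of principal series.
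\item Suppose $F^L_\lambda\otimes\sigma\subset\Pi\otimes\Qb$, where $\sigma$ is an irreducible unramified principal series of parameter $\varphi_\eta$. Then $R_L$ acts on it through the pseudocharacter of any crystalline $\wh L$-valued representation with Hodge--Tate cocharacter $\lambda+\theta$ and semisimplified Frobenius $\varphi_\eta$.
\item Let $\chi$ be $\kappa$-valued with $\chi_1/\chi_2\notin\{1,\varepsilon^{\pm1}\}$. The deformation ring $R$ of its pseudocharacter is a power series ring over $E$, respectively $\OO$. The Cayley--Hamilton algebra is
\[
\begin{pmatrix}R&Rb\\Rc&R\end{pmatrix},\qquad bc=fe_1,\quad cb=fe_2,
\]
where $f$ is one of the variables and generates the reducibility ideal. The functor $\Sigma\mapsto Y=\VV(\Sigma^\vee)$ is an anti-equivalence from the finite length representations with constituents $I_\alpha(\chi)$ and $I_\alpha(s_\alpha\chi)$ to the finite length modules over this algebra. It sends $I_\alpha(\chi)$ to $\chi_2$. Putting $Y_i=e_iY$, we have natural isomorphisms
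\begin{equation}\label{eq:ordV}
(\Ord\Sigma)_\chi^\vee\simeq Y_2/cY_1,\qquad(\Ord\Sigma)_{s_\alpha\chi}^\vee\simeq Y_1/bY_2 .
\end{equation}
\end{enumerate}
\end{theo}

When $\kappa=k$, part (3) concerns smooth representations on torsion $\OO$-modules. The idempotents $e_1,e_2$ are the spectral projectors of an element $g_0\in\GG$ with $\chi_1(g_0)\neq\chi_2(g_0)$.

For $\GL_2(\Qp)$ with a fixed central character, (1) and the equivalence in (3) are in \cite{Co,Pa2,Pa3,PT}; see in particular \cite[Theorems 1.2--1.4]{PT} and their consequences there for Banach representations. Part (2) follows from \cite{BB,BE,Pa1}. The version for $L$ follows by twisting. Indeed, since $p$ is odd, every deformation of the trivial character of the centre of $L$ extends uniquely to a deformation of the trivial character of $L$.

Here is the reason for \eqref{eq:ordV}. The modules with $Y_1=0$ are the modules over $R/f$, which is the deformation ring of $\chi$. Induction is exact and fully faithful from the successive extensions of $\chi$ to the corresponding subcategory. It is thus given by a surjective endomorphism of $R/f$, so it is an equivalence. By adjunction, the induction of $(\Ord\Sigma)_\chi$ is the largest subobject of $\Sigma$ in this subcategory. It corresponds to the largest quotient of $Y$ with $Y_1=0$.

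\subsection{Two density statements}
Let $P=LU$ be $B$ or some $P_\alpha$. Put $V_P=\Ord_PV$, and let $M_P$ be the dual of its unit ball. For $L=T$, let $R_L$ be the product of the deformation rings of the finitely many residual characters in $\Ord V$. In both cases let $A_P$ be the image of $A\wh\otimes R_L$ in the endomorphisms of $M_P$. It is a noetherian semilocal ring, and it carries a pseudocharacter $t_P$ of $\wh L$.

\begin{prop}\label{prop:classical}
The ring $A_P$ is reduced. It has a Zariski dense set of $\Qb$-points $y$ with the following property. For every extension of $y|_A$ to $A'$, the representation $\rho_y$ fixes a point of $\wh G/\wh P$ whose Levi quotient has pseudocharacter $t_P(y)$.
\end{prop}

\begin{proof}
\emph{Step 1: density.} Consider the weights $\lambda$ that are dominant for $G$, with $\langle\lambda,\alpha^\vee\rangle>0$ if $P=P_\alpha$. We claim that the matrix coefficients of the corresponding $F^L_\lambda$ span a dense subspace of $C(L_0,E)$.

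Polynomial functions are dense. Let $\delta$ be an algebraic character of $L$ that is positive on the simple coroots outside $L$. Multiplying by $\delta^{(p-1)p^n}$, which tends uniformly to $1$, we may restrict to $G$-dominant weights. Suppose $P=P_\alpha$. The same argument shows that a measure killing our matrix coefficients kills those of every $F^L_\lambda$ of dimension greater than $1$. It is then invariant under $\mathrm{SL}_2(\Zp)$, hence zero. This proves the claim.

As an $L_0$-representation, $V_P$ is a summand of a finite sum of copies of $C(L_0,E)$. So its $F^L_\lambda$-isotypic subspaces, for these $\lambda$, span a dense subspace.

\emph{Step 2: slopes.} Fix such a $\lambda$ and work over $\Qb$. The isotypic subspace is finite-dimensional. It generates an $A$-stable representation $F_\lambda^L\otimes\sigma$ of $L$, where $\sigma$ is smooth, of finite length and generated by spherical vectors.

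Let $\varphi_\eta$ be the parameter of a constituent of $\sigma$, and define $\nu\in X^*(T)_{\mathbf Q}$ by $\langle\nu,\mu\rangle=-v_p(\mu(\varphi_\eta))$. Since $V_P$ is unitary, the central character is unitary and the normalized spherical Hecke eigenvalues are integral. This says that $\nu$ lies in the convex hull of $W_L(\lambda+\theta)$. In particular $\langle\nu,\beta^\vee\rangle>0$ for every positive root $\beta$ outside $L$.

Call a central cocharacter $\mu$ of $L$ \emph{strict} if it is positive on the simple roots outside $L$. For such $\mu$,
\begin{equation}\label{eq:face}
\langle w\nu,\mu\rangle\leq\langle\lambda+\theta,\mu\rangle,\quad\text{with equality if and only if }w\in W_L .
\end{equation}
To see this, move $\nu$ by $W_L$ so that it is dominant. If $w\notin W_L$, then $w\geq s_\beta$ for a simple root $\beta$ outside $L$, and so $w\nu\leq s_\beta\nu$. The same statement holds with $\lambda+\theta$ in place of $\nu$.

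\emph{Step 3: semisimplicity.} As $\lambda$ is dominant, adjunction gives an $A[G]$-linear map $F_\lambda\otimes\Ind_{P^-}^G\sigma\to V\otimes\Qb$, where the induction is smooth. On the $U_0$-invariant functions supported on $P^-U_0$, this map is the inclusion of $F^L_\lambda\otimes\sigma$. Its image has the form $\bigoplus F_\lambda\otimes\pi_i$ as in Definition \ref{def:family}(3).

Let $J(\pi)$ be the summand of the Jacquet module $\pi_U$ on which the centre of $L$ has the same slopes as on $\sigma$. The action is normalized so that the open cell in $\Ind_{P^-}^G\sigma$ contributes $\sigma$. The functor $J$ is exact. By the geometric lemma and \eqref{eq:face}, $J(\Ind_{P^-}^G\sigma')=\sigma'$ for every subquotient $\sigma'$ of $\sigma$.

The map $\sigma\to\bigoplus J(\pi_i)$ is surjective by exactness. It is injective because $U_z$ is invertible on the vectors above and locally nilpotent on the kernel of $\pi_i^{U_0}\to(\pi_i)_U$. Each $\pi_i$ is a quotient of the induction of an irreducible $\sigma'$, so $J(\pi_i)$ is irreducible or zero. Hence $\sigma$ is a sum of irreducible spherical representations on which $A$ acts by characters. These are full principal series, since for $L=L_\alpha$ no twist of $F^L_\lambda$ by a character is unitary.

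By Theorem \ref{thm:gl2}(2), the ring $A_P$ acts on each summand by a character $y$. By Step 1 these characters embed $A_P$ in a product of fields. So $A_P$ is reduced and the points $y$ are dense.

\emph{Step 4: the stable parabolic.} Fix $y$, with its $\lambda$ and $\varphi_\eta$. Definition \ref{def:gal}(2) applies to $\rho_y$. For a strict $\mu$, let $r_\mu$ be the representation of $\wh G$ of highest weight $\mu$.

The eigenvalue $\mu(\varphi_\eta)$ on $D_{\rm st}(r_\mu\circ\rho_y)$ has strictly smallest slope, namely $-\langle\lambda+\theta,\mu\rangle$. This is also the smallest jump of the Hodge filtration. Its eigenline is therefore killed by monodromy and weakly admissible. It gives a stable line $\ell_\mu$ in $r_\mu\circ\rho_y$.

For strict $\mu$ and $\mu'$, the line $\ell_\mu\otimes\ell_{\mu'}$ lies in $r_{\mu+\mu'}$, because the other summands of $r_\mu\otimes r_{\mu'}$ have smaller Hodge--Tate weights. These are the Pl\"ucker relations. So the lines define a fixed point of $\wh G/\wh P$.

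Its Levi quotient $\rho_L$ is semistable. It has Hodge--Tate cocharacter $w(\lambda+\theta)$ and semisimplified Frobenius $w'\varphi_\eta$ for some $w,w'\in W$. The character $\mu\circ\rho_L$ is that of $\ell_\mu$, so \eqref{eq:face} gives $w,w'\in W_L$. If $L=L_\alpha$, then $\alpha^\vee(\varphi_\eta)\neq p^{\pm1}$ by Step 3, so $\rho_L$ is crystalline. Its pseudocharacter is $t_P(y)$, by Theorem \ref{thm:gl2}(2) for $L_\alpha$ and by class field theory for $T$.
\end{proof}

The next lemma uses the density argument of \cite{EP}.

\begin{lemm}\label{lem:tf}
Let $P=P_\alpha$ and let $\mathfrak f\subset R_L$ be the ideal of the reducible locus. Then $M_P[\mathfrak f]=0$.
\end{lemm}

\begin{proof}
Let $L_m\subset L_0$ be the $m$-th congruence subgroup, $m\geq1$. Choose $a\in M_2(\mathbf F_p)$ with irreducible characteristic polynomial, and a non-trivial character $\psi$ of $\mathbf F_p$. Define a character $\psi_m$ of $L_m$, trivial on $T'$, by $1+p^mX\mapsto\psi(\mathrm{tr}\,aX)$.

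Since $\psi_m\equiv1\bmod\varpi$, the characteristic function of each coset of $L_m$ is congruent to a $\psi_m$-eigenfunction. Hence the finite-dimensional eigenspaces $V_P^{\psi_m}$ span a dense subspace of $V_P$.

The matrix $a$ preserves no line, so $\psi_m$ is non-trivial on the intersection of $L_m$ with every maximal unipotent subgroup. Therefore a principal series has no $\psi_m$-eigenvector. Neither does a character, nor a twist of the continuous Steinberg representation, whose $\mathrm{SL}_2$-smooth vectors form the smooth Steinberg representation. By Theorem \ref{thm:gl2}(1), the support of $V_P^{\psi_m}$ in $\operatorname{Spec}R_L[1/p]$ avoids the reducible locus. Thus $\mathfrak fV_P^{\psi_m}=V_P^{\psi_m}$, and $M_P[\mathfrak f]$ vanishes on a dense subspace.
\end{proof}

\subsection{The family of Galois representations}
For a refinement $\fb$, let $S_{\fb,P}$ be the completed local ring of $A_P$ at the point given by $x$ and the pseudocharacter of $\chi_\fb$. It is zero if this point does not lie on $\operatorname{Spec}A_P$.

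\begin{prop}\label{prop:galois}
Every point of $A_P$ above $x$ is given by a refinement. The map $\wh A\to S_{\fb,P}$ is surjective and kills the ideal $\fj_P$ attached to $\fb$ by Lemma \ref{lem:ref}(2). Over $S_{\fb,P}$, the Levi quotient of $\rho$ has pseudocharacter $t_P$.
\end{prop}

\begin{proof}
Put $A'_P=A'\otimes_AA_P$. It is \'etale over $A_P$. So it is reduced, and the points above those of Proposition \ref{prop:classical} are dense. Let $Z\subset(\wh G/\wh P)_{A'_P}$ be the closed subscheme of fixed points whose Levi quotient has pseudocharacter $t_P$. The map $Z\to\operatorname{Spec}A'_P$ is proper with dense image, hence surjective.

By Lemma \ref{lem:ref}(1), each closed point of the fibre of $A_P$ above $x$ comes from a refinement. The fibre of $Z$ at such a point is a single reduced rational point. So $Z\to\operatorname{Spec}A'_P$ is a closed immersion near this point. It is an isomorphism there, because it is surjective and the target is reduced.

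Thus the fixed point lifts to $S_{\fb,P}$, with pseudocharacter $t_P$. By Lemma \ref{lem:ref}(2) this lift comes from $\wh A/\fj_P$. The values of $t_P$ therefore lie in the image of $\wh A$, and they topologically generate $S_{\fb,P}$ over $\wh A$. This proves surjectivity. It also shows that the fibre above $x$ has only closed points.
\end{proof}

In particular $\Ord\bV[\fp^n]$ is finite-dimensional and $\Ord_{P_\alpha}\bV[\fp^n]$ has finite length, for every $n$. Define
\[
N_\fb=M_B\otimes_{A_B}S_{\fb,B},\qquad d_\fb=\dim_\kappa N_\fb/\fp N_\fb .
\]
Then
\begin{equation}\label{eq:ordx}
\Ord\bV[\fp]\simeq\bigoplus_\fb\chi_\fb^{\oplus d_\fb}.
\end{equation}

\subsection{Proofs of Theorems C and B}
Fix $\fb$ and $\alpha$. Put $\chi=\chi_\fb$, $S=S_{\fb,P_\alpha}$ and
\[
\VV_{\fb,\alpha}=\VV(M_{P_\alpha})\otimes_{A_{P_\alpha}}S=\NN_1\oplus\NN_2,\qquad\NN_i=e_i\VV_{\fb,\alpha}.
\]

\begin{proof}[Proof of Theorem C]
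The parabolic, and with it $\tau:\GG\to\GL_2(S)$, is given by Proposition \ref{prop:galois}. The same proposition shows that $\tau$ is a module over the algebra of Theorem \ref{thm:gl2}(3). In a basis that diagonalizes $\tau(g_0)$,
\[
\tau(b)=\begin{pmatrix}0&\beta\\0&0\end{pmatrix},\qquad\tau(c)=\begin{pmatrix}0&0\\\gamma&0\end{pmatrix},\qquad\beta\gamma=f .
\]
By \eqref{eq:ordV} and passage to the limit, the completions of $M_B$ at $(x,\chi)$ and at $(x,s_\alpha\chi)$ are $\NN_2/c\NN_1$ and $\NN_1/b\NN_2$.

Apply Proposition \ref{prop:galois} to $B$. Over the quotient of $S$ that acts faithfully on $\NN_2/c\NN_1=N_\fb$, the refinement $\fb$ lifts. By uniqueness, its lift lies in the lifted parabolic. So $\tau$ has a stable line there that lifts the $\chi_1$-line. This line is stable under $g_0$, so it is the first coordinate line. Hence $\gamma$ kills $\NN_2/c\NN_1$.

If $\NN_1/b\NN_2\neq0$, then $s_\alpha\chi$ is the character of a refinement. That refinement lies in the same parabolic by Lemma \ref{lem:ref}(1), and the same argument shows that $\beta$ kills $\NN_1/b\NN_2$. So in all cases
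\[
\gamma\NN_2\subset c\NN_1,\qquad\beta\NN_1\subset b\NN_2 .
\]

By Lemma \ref{lem:tf}, the exactness of $\VV$ and the flatness of completion, $f$ is injective on $\VV_{\fb,\alpha}$. Hence $b:\NN_2\to\NN_1$ and $c:\NN_1\to\NN_2$ are injective. We obtain $S$-linear maps $u:\NN_2\to\NN_1$ and $u':\NN_1\to\NN_2$ with $cu=\gamma$ and $bu'=\beta$. Now
\[
f\,uu'=b(cu)u'=\gamma\,bu'=\gamma\beta=f .
\]
So $uu'=1$, and likewise $u'u=1$. Use $u$ to identify $\NN_1$ and $\NN_2$ with one module $\NN$. Then $b=\beta$ and $c=\gamma$, which says that $\VV_{\fb,\alpha}\simeq\tau\otimes_S\NN$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The first assertion is part of Proposition \ref{prop:galois}. For the second, Lemma \ref{lem:ref}(3) lets us assume that $\fb'$ is in relative position $s_\alpha$ to $\fb$. The preceding proof gives $N_\fb\simeq\NN/\gamma\NN$ and $N_{\fb'}\simeq\NN/\beta\NN$. Both refinements lift modulo $\fa$, so $\beta,\gamma\in\fa S$. Both sides are therefore isomorphic to $\NN/\fa\NN$.
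\end{proof}

Taking $\fa$ maximal, we see that the integers $d_\fb$ have a common value $d$. Since $\gamma$ lies in the maximal ideal of $S$, we also have $\dim\NN/\fp\NN=d$. So Theorem C identifies the part of $\Ord_{P_\alpha}\bV[\fp]$ in the block of $I_\alpha(\chi_\fb)$. It is
\begin{equation}\label{eq:block}
\mathcal E_{\fb,\alpha}^{\oplus d}\ \text{ if }\alpha\in\Delta_\fb,\qquad\bigl(I_\alpha(\chi_\fb)\oplus I_\alpha(s_\alpha\chi_\fb)\bigr)^{\oplus d}\ \text{ if }\alpha\notin\Delta_\fb .
\end{equation}
Here $\mathcal E_{\fb,\alpha}$ is the non-split extension of $I_\alpha(s_\alpha\chi_\fb)$ by $I_\alpha(\chi_\fb)$. By Proposition \ref{prop:galois}, no other blocks occur.

\section{Extensions of principal series by an eigenspace}\label{sec:ext}

Let $\xi\in\Ext^1_G(I(\chi),\bV[\fp])$ be represented by $\Sigma$, and let $A$ act on $\Sigma$ through $x$. Pushing out along $\bV[\fp]\subset\bV$ gives an exact sequence of $A[G]$-modules
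\[
0\to\bV\to\wt\bV\to I(\chi)\to0,\qquad\wt\bV[\fp]=\Sigma .
\]
It splits over $G_0$ by Definition \ref{def:family}(1). By Section \ref{sec:ord} we get an exact sequence of $A[T]$-modules
\begin{equation}\label{eq:push}
0\to\Ord\bV\to\Ord\wt\bV\to\chi\to0,
\end{equation}
whose class is additive in $\xi$. The first use of this sequence is a variant of an argument of Pa\v sk\=unas in \cite[\S4.3]{BH}.

\begin{lemm}\label{lem:vanish}
If $\chi$ is not the character of a refinement, then $\Hom_G(I(\chi),\bV[\fp])$ and $\Ext^1_G(I(\chi),\bV[\fp])$ are zero.
\end{lemm}

\begin{proof}
The first group vanishes by \eqref{eq:ordx}. By Proposition \ref{prop:galois}, the ideal of $(x,\chi)$ in $A[T]$ generates the unit ideal of $A_B\otimes_\OO\kappa$. Hence \eqref{eq:push} splits over $A[T]$. By adjunction we obtain an $A$-linear section $I(\chi)\to\wt\bV$, and it lands in $\wt\bV[\fp]=\Sigma$.
\end{proof}

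For a representation $\Pi$ of $G$, induction followed by the counit of the adjunction gives a map
\[
\iota_\alpha:\Ext^1_{L_\alpha}(I_\alpha(\chi),\Ord_{P_\alpha}\Pi)\to\Ext^1_G(I(\chi),\Pi).
\]
We call a class \emph{toral}, for $G$ or for $L_\alpha$, if it is obtained in the same way from $T$. Equivalently, $\Ord$ of the extension surjects onto $\chi$. Toral classes form a subspace, and $\iota_\alpha$ preserves them.

\begin{prop}\label{prop:indep}
Let $\chi=\chi_\fb$, and for each $\alpha\in\Delta$ let $\xi_\alpha\in\Ext^1_{L_\alpha}(I_\alpha(\chi),\Ord_{P_\alpha}\bV[\fp])$. If $\sum_\alpha\iota_\alpha(\xi_\alpha)=0$, then every $\xi_\alpha$ is toral.
\end{prop}

\begin{proof}
If $\kappa=k$, all rings and modules in this proof are reduced modulo $\varpi$.

\emph{Step 1: the normal space.} Let $(R^\square,\fm)$ be the framed deformation ring of $\rho_x$ over $\kappa$. It maps to $\wh A$. Let $\fj=\fj_B$ and $\fj_\alpha=\fj_{P_\alpha}\subset\fj$ be its ideals attached to $\fb$.

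By genericity and local duality, $H^2(\GG,-)$ vanishes on all subquotients of $\Lie\wh G$. For the trivial character this uses that $p$ is odd. So $R^\square$ and $R^\square/\fj$ are formally smooth, and
\[
(\fj/\fm\fj)^\vee=H^1(\GG,\Lie\wh G/\Lie\wh B).
\]
A functional that vanishes on $\fj_\alpha$ comes from a tangent vector along which the parabolic lifts. It therefore lies in $H^1(\GG,\Lie\wh P_\alpha/\Lie\wh B)$. These subspaces are linearly independent as $\alpha$ varies, because $\Lie\wh G/\sum_\alpha\Lie\wh P_\alpha$ has no invariants.

\emph{Step 2: an invariant of extensions.} Given $\xi$, dualize \eqref{eq:push} and complete at $(x,\chi)$. The duals are finitely generated over $A\wh\otimes R_T$, with $p$ inverted if $\kappa=E$. So we get an exact sequence of $\wh A$-modules
\[
0\to\kappa\to\wt N\to N_\fb\to0,\qquad\wt N=\varprojlim_n\,(\Ord\wt\bV[\fp^n])_\chi^\vee .
\]
The ideal $\fj$ kills $N_\fb$. Its action on $\wt N$ therefore defines a bilinear form
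\[
\partial\xi:\fj/\fm\fj\times N_\fb/\fp N_\fb\to\kappa,
\]
which is additive in $\xi$.

Suppose $\xi=\iota_\alpha(\xi_\alpha)$, and let $\Sigma_\alpha$ represent $\xi_\alpha$. The unit of the adjunction identifies $\Ord_{P_\alpha}\wt\bV$ with the pushout of $\Sigma_\alpha$ along $\Ord_{P_\alpha}\bV[\fp]\subset\Ord_{P_\alpha}\bV$. Its $\fp^n$-torsion is $\Ord_{P_\alpha}\bV[\fp^n]+\Sigma_\alpha$. By Proposition \ref{prop:galois}, $\fj_\alpha$ kills the part of this space in the block of $I_\alpha(\chi)$. So $\partial\iota_\alpha(\xi_\alpha)$ vanishes on $\fj_\alpha$. The hypothesis and Step 1 now give $\partial\iota_\alpha(\xi_\alpha)=0$ for each $\alpha$ separately.

\emph{Step 3: one simple root.} Fix $\alpha$ and keep only the block of $I_\alpha(\chi)$. By Theorem C, the module $Y=\VV(\Sigma_\alpha^\vee)$ is an extension
\[
0\to\chi_2\to Y\to\tau\otimes\NN/\fp\NN\to0 .
\]
Thus $Y_1=\NN/\fp\NN$, and $c$ maps $Y_1$ into the line $\chi_2$. The pushout above corresponds to the fibre product
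\[
\wt Y=(\tau\otimes\NN)\times_{\tau\otimes\NN/\fp\NN}Y,
\]
and $\wt N=\wt Y_2/c\wt Y_1$ by \eqref{eq:ordV}.

Let $n\in\NN$ have reduction $\bar n$, and lift it to $(n,y)\in\wt Y_2$. The algebra $\wh A$ acts on $Y$ through $x$, so $\gamma\cdot(n,y)=(\gamma n,0)$. On the other hand, $c$ sends $(n,\bar n)\in\wt Y_1$ to $(\gamma n,c\bar n)$. Hence
\[
\gamma\cdot(n,y)=-c\bar n\quad\text{in }\kappa\subset\wt N .
\]
We have $\gamma\in\fj S$, since $\fb$ lifts modulo $\fj S$. By Step 2, $\fj$ kills $\wt N$. It follows that $cY_1=0$. By \eqref{eq:ordV}, $(\Ord\Sigma_\alpha)_\chi$ then has dimension $d+1$, so it surjects onto $\chi$.
\end{proof}

\section{Application to the representations of Breuil and Herzig}\label{sec:bh}

\subsection{The representation $\Pi(\rho_x)^{\ord}$}
In our notation, the construction of \cite[\S\S3.2--3.4]{BH} reads
\[
\Pi(\rho_x)^{\ord}=\bigoplus_\fb\Pi_\fb .
\]
The refinements correspond to the elements $w$ of their set $W_C$, and $\Delta_\fb$ corresponds to the simple roots in $w^{-1}C$.

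The representation $\Pi_\fb$ is multiplicity free with socle $I(\chi_\fb)$. Its constituents are the $I(s_J\chi_\fb)$, where $J\subset\Delta_\fb$ runs over the sets of pairwise orthogonal roots and $s_J=\prod_{\alpha\in J}s_\alpha$. These principal series are irreducible by \cite{Ab} and \cite{AH}. For $\alpha\in\Delta_\fb$, the representation $\Pi_\fb$ contains $\Ind_{P_\alpha^-}^G\mathcal E_{\fb,\alpha}$.

We use two theorems of Hauseux, which hold in both characteristics.

\begin{theo}[{\cite[Th\'eor\`eme 1.1]{Ha1}, \cite[Th\'eor\`eme 1.2]{Ha2}}]\label{thm:hauseux}
\leavevmode
\begin{enumerate}
\item Let $\chi$ be generic. Then $\Ext^1_G(I(\chi'),I(\chi))$ is $\Ext^1_T(\chi,\chi)$ if $\chi'=\chi$. It has dimension $1$ if $\chi'=s_\alpha\chi$ with $\alpha\in\Delta$, and it is zero otherwise.
\item $\Pi_\fb$ is the largest admissible representation with socle $I(\chi_\fb)$ whose other constituents are principal series different from all the $I(\chi_{\fb'})$.
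\end{enumerate}
\end{theo}

\begin{lemm}\label{lem:span}
For any refinements $\fb$ and $\fb'$, the space $\Ext^1_G(I(\chi_{\fb'}),\Pi_\fb)$ is spanned by the images of the maps $\iota_\alpha$.
\end{lemm}

\begin{proof}
Let $w$ be the position of $\fb'$ relative to $\fb$. By Theorem \ref{thm:hauseux}(1), a constituent $I(s_J\chi_\fb)$ contributes only if $w=s_J$ or $w=s_Js_\alpha$ with $\alpha\in\Delta$. By \eqref{eq:gallery}, either $J=\emptyset$, or $J=\{\alpha\}$ and $w=1$.

For $J=\emptyset$, the classes are toral if $w=1$. If $w=s_\alpha$, they are induced from $L_\alpha$. Indeed the $\Ext^1$ group for $L_\alpha$ is non-zero by Theorem \ref{thm:gl2}(3), and induction is injective on it.

For $J=\{\alpha\}$, it suffices to find an extension of $I_\alpha(\chi_\fb)$ by $\mathcal E_{\fb,\alpha}$ that stays non-split modulo the socle of $\mathcal E_{\fb,\alpha}$. Choose a map $R\to\kappa[t]/t^2$ sending $f$ to $t$. Take $Y_2=\kappa[t]/t^2$ and $Y_1=\kappa$, let $b$ be reduction, and let $c$ be multiplication by $t$. Under Theorem \ref{thm:gl2}(3), this module gives the required extension.
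\end{proof}

\subsection{Proof of Theorem A}
By \eqref{eq:gallery}, $s_J\chi_\fb$ is not the character of a refinement when $\emptyset\neq J\subset\Delta_\fb$. Lemma \ref{lem:vanish} then shows that restriction
\[
\Hom_G(\Pi_\fb,\bV[\fp])\to\Hom_G(I(\chi_\fb),\bV[\fp])
\]
is bijective. The target has dimension $d$ by \eqref{eq:ordx}. We obtain a map
\[
\Psi:=\bigl(\Pi(\rho_x)^{\ord}\bigr)^{\oplus d}\to\bV[\fp].
\]
It is injective on the socle, hence injective. Comparison with \eqref{eq:ordx} and \eqref{eq:block} gives
\begin{equation}\label{eq:same}
\Ord\Psi=\Ord\bV[\fp],\qquad\Ord_{P_\alpha}\Psi=\Ord_{P_\alpha}\bV[\fp]\quad(\alpha\in\Delta).
\end{equation}

Suppose that $\Psi\neq\bV[\fp]^{\ord}$. Then there is a subrepresentation $\Psi\subset\Sigma\subset\bV[\fp]$ such that $\Sigma/\Psi$ is an irreducible principal series $I(\chi)$. Let $\xi\in\Ext^1_G(I(\chi),\Psi)$ be its class. By \eqref{eq:same} we have $\Ord\Sigma=\Ord\Psi$. So $\xi$ is not toral, and in particular it is non-zero.

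Assume first that $\chi$ is not the character of a refinement. Some component of $\xi$ is a non-split extension of $I(\chi)$ by some $\Pi_\fb$. It has socle $I(\chi_\fb)$, which contradicts Theorem \ref{thm:hauseux}(2).

Assume now that $\chi$ is the character of a refinement. By Lemma \ref{lem:span} we can write $\xi=\sum\iota_\alpha(\xi_\alpha)$. The image of $\xi$ in $\Ext^1_G(I(\chi),\bV[\fp])$ is zero, because $\Sigma\subset\bV[\fp]$. By \eqref{eq:same} and Proposition \ref{prop:indep}, every $\xi_\alpha$ is toral. Hence $\xi$ is toral, a contradiction.

This proves that $\bV[\fp]^{\ord}=\Psi$. By \eqref{eq:ordx}, $d\geq1$ if and only if $\Ord\bV[\fp]\neq0$.

Finally, suppose that $\kappa=E$ and that $V[\fp]$ contains $F_\lambda\otimes\pi$, with $\pi$ irreducible and Iwahori-spherical. The representation $\rho_x$ is semistable and Borel-valued. So a $W$-conjugate $\chi$ of its diagonal character equals $\lambda\eta\cdot(\varepsilon\circ\theta)$, where $\varphi_\eta$ is the parameter of $\pi$.

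For a positive root $\alpha$, the number $\alpha^\vee(\varphi_\eta)$ has valuation $-\langle\lambda+\theta,\alpha^\vee\rangle<0$. It differs from $p^{-1}$, since $\chi\circ\alpha^\vee\neq\varepsilon$. By \cite{Ca}, the smooth representation $\Ind_{B^-}^G\eta$ is irreducible, so it equals $\pi$.

The representation $F_\lambda\otimes\pi\subset I(\chi)$ contains the line $\Ord I(\chi)$ and is generated by it. A map from $F_\lambda\otimes\pi$ to $V[\fp]$ sends this line to ordinary vectors, so it extends uniquely to $I(\chi)$ by adjunction. Hence
\[
\Hom_G(F_\lambda\otimes\pi,V[\fp])=\Hom_T(\chi,\Ord V[\fp]).
\]
This space is non-zero, so it has dimension $d$ by \eqref{eq:ordx}. \qed

\end{document}
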